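\documentclass[11pt]{amsart}
\usepackage{amssymb,mathrsfs,fullpage}

\newtheorem{theorem}{Theorem}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}
\newtheorem*{remarks}{Remarks}

\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\inv}{^{-1}}
\newcommand{\K}{\mathbf{K}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\B}{\mathscr{B}}
\DeclareMathOperator{\hgt}{ht}

\begin{document}

\title{Simplicity of Kac-Moody groups over arbitrary fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\footnotesize {\bf Abstract:}~Consider a minimal Kac-Moody group, split or almost split, whose Weyl group is irreducible, infinite and non-affine. We prove that the subgroup generated by its root groups is simple modulo its center over every field with at least four elements, and virtually so over $\F_2$ and $\F_3$. Caprace and R\'emy obtained this for finite fields large enough to make the group a lattice. Our theorem covers the remaining finite fields and all infinite fields, including those of characteristic zero. The proof uses only the twin building and the commutation relations.}

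\section*{Introduction}

J.~Tits attached a minimal Kac-Moody group $\Lambda$ to a generalized Cartan matrix (with a root datum) and a field $\K$ \cite{Ti87}. Its almost split forms are studied in \cite{Rem02}. Such a group is endowed with root groups, and it acts on a pair of twinned buildings whose type is the Weyl group $(W,S)$. When $W$ is finite one recovers isotropic reductive groups, whose simplicity properties are classical \cite{Ti64}. When the matrix is affine one gets groups such as $\mathrm{SL}_n(\K[t,t\inv])$, which have many congruence quotients.

For the other irreducible Weyl groups, the fundamental result is due to P.-E.~Caprace and B.~R\'emy \cite[Theorem 20]{CR09}. They prove simplicity, up to center and finite index, when $\K=\F_q$ and the growth series of $W$ converges at $1/q$. This condition holds for $q\geq |S|$. It makes $\Lambda$ a lattice for the product of its two buildings, so that the normal subgroup theorem of \cite{BS06} and \cite{Rem05} is available. Small finite fields and infinite fields are both left open in \cite{CR09}.

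Since then, S.~Bischof has shown that the convergence also holds for $q=|S|-1$ when $W$ is $2$-spherical \cite{Bis}. Simplicity over algebraic closures of finite fields follows from the finite case, and J.~Morita and R\'emy extended it to indefinite matrices of size two \cite{MR}. There are also simplicity theorems for \emph{completed} Kac-Moody groups, see \cite{Mar14}, but these do not determine the normal subgroups of $\Lambda$. For non-affine infinite $W$ we know of no earlier simplicity theorem over a finite field for which $\Lambda$ is not a lattice, nor over a field which is not algebraic over a finite field.

We remove every assumption on the field. Write $\Lambda^\dagger$ for the subgroup generated by the root groups.

\medskip
{\bf Simplicity theorem.} {\it Let $\Lambda$ be a split or almost split Kac-Moody group over an arbitrary field $\K$, whose Weyl group is irreducible, infinite and non-affine. Then $\Lambda^\dagger$ has a normal subgroup $\Lambda^0$ of finite index with the following properties.
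\begin{itemize}
\item[(i)] The group $\Lambda^0/Z(\Lambda^0)$ is simple.
\item[(ii)] A subgroup of $\Lambda$ which is normalized by $\Lambda^\dagger$ and does not centralize it contains $\Lambda^0$.
\item[(iii)] If $|\K|\geq 4$, then $\Lambda^0=\Lambda^\dagger$. If $|\K|=3$ or if $\Lambda$ is split, then $\Lambda^0=[\Lambda^\dagger,\Lambda^\dagger]$.
\end{itemize}}
\medskip

For an indecomposable matrix of indefinite type and size at least three, the Weyl group is infinite and non-affine. Moreover simply connected split groups are generated by their root groups. We therefore have the following special case, which applies for instance to $E_{10}$ and $E_{11}$ over $\mathbf{Q}$, $\R$ or $\mathbf{C}$.

\medskip
{\bf Indefinite type corollary.} {\it Let $A$ be an indecomposable generalized Cartan matrix of indefinite type and size at least three. For every field $\K$ with $|\K|\geq4$, the simply connected minimal Kac-Moody group $\mathcal{G}_A(\K)$ is simple modulo its center.}
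\medskip

The restriction on the size cannot be dropped: over each finite field, some indefinite matrices of size two give groups isomorphic to affine ones \cite[Introduction]{CR12}. We prove nothing about size two, where $W$ is infinite dihedral, hence affine. That case is still open in general; see \cite{CR12} and \cite{MR} for what is known.

The proof does not use measures, completions or \cite{BS06}. Let $H$ be a non-central normal subgroup of $\Lambda^\dagger$. By a lemma of Tits, $H$ is transitive on the chambers of each building. We use this to replace the generators of $\Lambda^\dagger$, modulo $H$, by elements which all commute with one and the same root group. That root group is then central modulo $H$, which forces $\Lambda^\dagger/H$ to be nilpotent.

The root group is found in one of two ways. If $W$ has an infinite proper standard parabolic subgroup, we move the generators into the pointwise stabilizer of the corresponding residue. This step begins like Tits' simplicity proof for $BN$-pairs \cite{Ti64}. Otherwise $W$ is a cocompact reflection group of a real hyperbolic space. We then build a gallery in the positive building along which the codistances from two given negative chambers grow simultaneously. This is possible because galleries can diverge in a hyperbolic space of dimension at least two. The idea that such divergence is what separates the non-affine case from the affine one comes from the hyperbolic configurations of roots used in \cite[\S\S3--4]{CR09} to control finite quotients.

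\medskip
{\bf Structure of the paper.} Sect.~\ref{s:not} recalls the standard facts we need. Sect.~\ref{s:int} isolates the one property of Kac-Moody groups that the proof uses, which we call integrality. Sect.~\ref{s:par} and Sect.~\ref{s:hyp} produce a central root group in the two cases above. Sect.~\ref{s:simple} proves the simplicity theorem, first for integral twin root data.

\setcounter{section}{-1}
\section{Notation and general references}\label{s:not}

\subsection{About roots}
Let $(W,S)$ be a Coxeter system with $S$ finite and length function $\ell$. Roots are viewed as half-spaces of $W$. Their set is $\Phi$, a root is positive if it contains $1$, and $\alpha_s=\{w:\ell(sw)>\ell(w)\}$ is the simple root attached to $s\in S$. A pair $\{\alpha,\beta\}$ is \emph{prenilpotent} if $\alpha\cap\beta$ and $(-\alpha)\cap(-\beta)$ are nonempty. In that case $]\alpha,\beta[$ is the set of roots $\gamma\neq\alpha,\beta$ which contain the first intersection and miss the second.

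Suppose that $(W,S)$ is the Weyl group of a generalized Cartan matrix $A$ \cite{Kac}. We then identify $\Phi$ with the set of real roots in $\bigoplus_s\Z\alpha_s$, so that $w\in\alpha$ means $w\inv\alpha>0$. The reflection in $\alpha$ is $r_\alpha:\beta\mapsto\beta-\la\beta,\alpha^\vee\ra\alpha$, and the pairings $\la\beta,\alpha^\vee\ra$ are integers. We have
\begin{equation}\label{eq:sign}
\beta\subseteq\alpha\quad\Longrightarrow\quad \la\beta,\alpha^\vee\ra>0\ \text{ and }\ \la\alpha,\beta^\vee\ra>0 .
\end{equation}
Indeed, for $w\in\beta$ the roots $w\inv\alpha$ and $w\inv\beta$ are positive, while $w\inv r_\alpha\beta$ is negative. This gives the first inequality, and the second follows from $-\alpha\subseteq-\beta$.

If $W$ is irreducible, a $W$-invariant subspace containing $\alpha_s$ contains $\alpha_t$ for every neighbor $t$ of $s$ in the diagram. Hence \emph{every $W$-orbit of roots spans $\bigoplus_s\R\alpha_s$}. In particular these orbits are infinite when $W$ is.

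\subsection{About twin root data and twin buildings}
Let $(\Lambda,\{U_\alpha\}_{\alpha\in\Phi})$ be a twin root datum of irreducible type $(W,S)$, with $|S|\geq2$. The axioms are listed in \cite[\S0.3]{CR09}, and the theory is developed in \cite[Chapters 5, 6 and 8]{AB} and \cite{Rem02}. We put
$$G=\Lambda^\dagger,\qquad Z=Z(G),\qquad X_s=\la U_{\alpha_s},U_{-\alpha_s}\ra .$$
The group $G$ is generated by the $X_s$. It acts chamber-transitively on each of two thick buildings $\B_+$ and $\B_-$, which we view as sets of chambers. The standard twin apartment consists of the chambers $wc_\pm$, for $w\in W$. The stabilizer $T$ of the pair $(c_+,c_-)$ in $G$ normalizes every root group. Each $w\in W$ has a lift $n_w\in G$, which acts as $w$ on the twin apartment and conjugates $U_\alpha$ to $U_{w\alpha}$. One can take $n_s\in X_s$. We write $B(c_+,r)$ for the ball of radius $r$ for the gallery distance. We use the following facts.

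\begin{itemize}
\item[(T1)] For a prenilpotent pair of distinct roots, $[U_\alpha,U_\beta]\leq\la U_\gamma:\gamma\in\,]\alpha,\beta[\,\ra$. In particular $[U_{\alpha_s},U_{-\alpha_t}]=1$ for $s\neq t$.

\item[(T2)] The group $U_\alpha$ fixes $wc_+$ for $w\in\alpha$, and fixes $wc_-$ for $w\notin\alpha$. Suppose that the wall of $\alpha$ separates $x$ from $xs$, and let $\epsilon$ be a sign. Then $U_\alpha$ fixes one of $xc_\epsilon$, $xsc_\epsilon$ and is simply transitive on the other chambers of their panel. In particular this panel is equal to $U_\alpha\cdot\{xc_\epsilon,xsc_\epsilon\}$.

\item[(T3)] There is a $G$-invariant codistance $\delta^*:\B_-\times\B_+\to W$ with $\delta^*(xc_-,yc_+)=x\inv y$. Replacing either argument by an adjacent chamber changes its length by at most $1$. If $\delta^*(e,d)=x$, then $\delta^*(e,\cdot)$ takes its values in $\{x,xs\}$ on the $s$-panel of $d$. Exactly one chamber of this panel gives the longer of these two elements.

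\item[(T4)] The kernel of the action of $\Lambda$ on either building is the centralizer of $G$ \cite[\S1.1]{CR09}. A normal subgroup of $G$ which is not contained in $Z$ is transitive on $\B_+$ and on $\B_-$. This is Tits' lemma \cite[IV.2.7, Lemme 2]{Bou}.
\end{itemize}

We note one consequence of (T2): \emph{an element of $G$ fixing $c_-$ and all of $B(c_+,1)$ belongs to $Z$}. Indeed it lies in $T$, so it normalizes each $U_{\pm\alpha_s}$. It also acts trivially on a panel on which that group acts faithfully, so it centralizes it.

\section{Integral twin root data}\label{s:int}

\subsection{The integrality condition}
We call the twin root datum \emph{integral} if $(W,S)$ is the Weyl group of a generalized Cartan matrix $A$ and there is an integer $C\geq1$ with the following property.
\begin{itemize}
\item[(INT)] For every prenilpotent pair of distinct roots $\{\alpha,\beta\}$,
$$[U_\alpha,U_\beta]\leq\la U_\gamma:\gamma\in\Phi,\ C\gamma\in\Z_{>0}\alpha+\Z_{>0}\beta\ra .$$
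\end{itemize}

\begin{prop}\label{prop:KM}
The twin root datum of a split or almost split Kac-Moody group over any field is integral.
\end{prop}

\begin{proof}
In the split case, (INT) with $C=1$ is one of the defining relations \cite[3.6]{Ti87}.

Let $\Lambda$ be almost split. We recall the description of its twin root datum from \cite[Chapitre 12]{Rem02}; see also \cite[\S2]{Rou}. Over a separable closure, $\Lambda$ becomes a split group with root groups $\widetilde U_\alpha$. The relative apartment spans a subspace $V$ of the space containing the Tits cone of that group. The distinct nonzero restrictions to $V$ of the absolute simple roots form a basis of the lattice $Q$ generated by the restrictions of all roots. The group $W$ acts faithfully on $V$, by restrictions of elements of the absolute Weyl group. Each $s\in S$ is the unique reflection of $W$ in the kernel of one of these basis vectors, say $a_s$. The relative roots are the half-spaces defined by the forms $a=wa_s$. The set $\widetilde\Phi(a)$ of absolute real roots which restrict to a positive multiple of $a$ is finite, and $U_a$ is the group of Galois-fixed points of $\la\widetilde U_\alpha:\alpha\in\widetilde\Phi(a)\ra$.

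Since $W$ preserves $Q$, we have $s(a_t)=a_t-A_{st}a_s$ with $A_{st}\in\Z$. For $s\neq t$ we have $A_{st}\leq0$, because $s(a_t)$ is the restriction of a root. If $A_{st}=0$, then $sts=t$, and so $A_{ts}=0$. Thus $A$ is a generalized Cartan matrix, with Weyl group $(W,S)$ and real roots $wa_s$. These roots are primitive in $Q$ and form finitely many orbits. Hence there is $k_0$ such that, for every $a$, each element of $\widetilde\Phi(a)$ restricts to $ka$ for some integer $1\leq k\leq k_0$.

Let $\{a,b\}$ be a prenilpotent pair of distinct relative roots. Let $\Psi$ be the set of absolute real roots whose restriction lies in $\Z_{>0}a+\Z_{>0}b$. It is a Galois-stable nilpotent set, and the relations of the split group give $[U_a,U_b]\leq\la\widetilde U_\alpha:\alpha\in\Psi\ra$. The wall of each root of $\Psi$ crosses the relative apartment, so $\Psi$ is partitioned by its intersections with the sets $\widetilde\Phi(c)$. An element of $\la\widetilde U_\alpha:\alpha\in\Psi\ra$ is uniquely an ordered product of elements of the Galois-stable groups generated by these parts. If it is Galois-fixed, so are its factors. This proves (INT) with $C=k_0!$.
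\end{proof}

\emph{From now on the twin root datum is integral, and $W$ is irreducible, infinite and non-affine.} When $H$ is a normal subgroup of $G$, we write $\pi:G\to G/H$ for the projection.

\subsection{Fixed points of root groups}
The next lemma is the property called (FPRS) in \cite[\S2.1]{CR09}, where it is proved for Kac-Moody groups. Under (INT) it has a short proof.

\begin{lem}\label{lem:fix}
For each $r\geq0$, all but finitely many positive roots $\alpha$ are such that $U_\alpha$ fixes $B(c_+,r)$ pointwise.
\end{lem}

\begin{proof}
Let $\hgt(\alpha)$ be the sum of the coefficients of $\alpha$, and let $\hgt_s(\alpha)$ be the same sum with the coefficient of $\alpha_s$ omitted. Note that $\hgt_s(s\alpha)=\hgt_s(\alpha)$. Put $M=1+\max_{s\neq t}|A_{st}|\geq2$. If $\alpha\neq\alpha_s$ is positive, then so is $s\alpha$, and this gives $\hgt(\alpha)\leq M\hgt_s(\alpha)$.

We show by induction on $r$ that $U_\alpha$ fixes $B(c_+,r)$ whenever $\hgt(\alpha)\geq(MC)^r$. The case $r=0$ is clear. Let $r\geq1$ and $d\in B(c_+,r)$. Choose $s$ such that the $s$-panel of $c_+$ contains a chamber at distance at most $r-1$ from $d$. One of the pairs $\{\alpha,\pm\alpha_s\}$ is prenilpotent, say $\{\alpha,\beta\}$. By (T2) we have $d=gd'$ with $d'\in B(c_+,r-1)$ and $g\in U_\beta\cup U_\beta n_s$. By (INT), the group $g\inv U_\alpha g$ lies in the subgroup generated by the $U_\theta$ with $\hgt_s(\theta)\geq\hgt_s(\alpha)/C$. These roots are positive, of height at least $(MC)^{r-1}$. So $g\inv U_\alpha g$ fixes $d'$, and $U_\alpha$ fixes $d$.
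\end{proof}

\subsection{Quotients in which a root group is trivial}
The way commutation relations are exploited below is close to the proof of \cite[Theorem 15]{CR09} and to the computation of finite quotients in \cite{CR12}.

\begin{lem}\label{lem:nil}
Let $H$ be a normal subgroup of $G$ containing a root group. Then $G/H$ is nilpotent of class at most $|S|-1$.
\end{lem}

\begin{proof}
By normality, $H$ contains some $X_s$. Let $t$ be a neighbor of $s$ in the diagram. We claim that $\pi(X_t)$ is central.

The roots $\alpha_t$ and $-s\alpha_t$ both contain $st$, and neither contains $t$. So they form a prenilpotent pair, and every root of $]\alpha_t,-s\alpha_t[$ contains $st$ but not $t$. The gallery $t,1,s,st$ shows that the only candidate is $-\alpha_s$. By (T1), the groups $\pi(U_{\alpha_t})$ and $\pi(U_{-s\alpha_t})$ commute. The latter is $\pi(U_{-\alpha_t})$, since $n_s\in H$. Hence $\pi(U_{\alpha_t})$ is normal in $\pi(X_t)$, and so it is equal to its conjugate $\pi(U_{-\alpha_t})$. Thus $\pi(X_t)=\pi(U_{\pm\alpha_t})$ is abelian. By the last assertion of (T1), it also commutes with $\pi(U_{\pm\alpha_{t'}})$ for all $t'\neq t$. This proves the claim.

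Apply the claim to the successive quotients of $G/H$ by its upper central series. We find that the $j$-th center contains $\pi(X_t)$ for every $t$ within distance $j$ of $s$ in the diagram. The lemma follows because the diagram is connected.
\end{proof}

\section{Infinite proper parabolic subgroups}\label{s:par}

\begin{prop}\label{prop:par}
Assume that $W_J$ is infinite for some $J\subsetneq S$. Let $H$ be a normal subgroup of $G$ containing $Z$ properly. Then the image of some root group is central in $G/H$.
\end{prop}

\begin{proof}
Let $R$ be the $J$-residue of $c_-$. Let $P$ be its stabilizer in $G$, and let $V\triangleleft P$ be its pointwise stabilizer. Let $\Phi_J$ be the set of roots in the span of the $\alpha_s$ with $s\in J$; these are the roots whose wall cuts $W_J$. Let $\Theta$ be the set of negative roots outside $\Phi_J$. A root of $\Theta$ is disjoint from $W_J$. Every $W$-orbit of roots meets $\Theta$, since it spans the root space and is stable under change of sign.

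\smallskip
\emph{Step 1: $U_\gamma\leq V$ for all $\gamma\in\Theta$.} Choose $z\in\gamma$ and put
$$U'=\la U_\theta:\theta\in\Theta,\ z\in\theta\ra,\qquad Y=\la U_\beta:\beta\in\Phi_J,\ z\in\beta\ra .$$
For $\theta$ and $\beta$ as in these definitions, the pair $\{\theta,\beta\}$ is prenilpotent: both roots contain $z$, and $-\beta$ meets $W_J\subseteq-\theta$. A root which is a positive combination of $\theta$ and $\beta$ again lies in $\Theta$ and contains $z$. So $Y$ normalizes $U'$, by (INT). Now $U'$ fixes $W_Jc_-$ pointwise. Moreover $Y$ contains one of the two root groups attached to each wall cutting $W_J$, so (T2) and induction along galleries give $R\subseteq YW_Jc_-$. Hence $U'$ fixes $R$ pointwise, and so does $U_\gamma\leq U'$.

\smallskip
\emph{Step 2: $G=HV$.} By (T4) we have $G=HP$, so $HV$ is normal in $G$. By Step 1 it contains a conjugate of every root group.

\smallskip
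\emph{Step 3: conclusion.} Let $\alpha$ be one of the $2|S|$ roots $\pm\alpha_s$. Write $\alpha=w\gamma$ with $\gamma\in\Theta$, and $n_w=hk$ with $h\in H$ and $k\in V$. The group $V_\alpha=kU_\gamma k\inv$ is contained in $V$, and $\pi(V_\alpha)=\pi(U_\alpha)$. Each $V_\alpha$ fixes a chamber of $\B_+$. So there is $r$ such that $vB(c_+,1)\subseteq B(c_+,r)$ for every $v$ in any of these finitely many groups.

As $W_J$ is infinite, Lemma~\ref{lem:fix} provides a positive root $\beta\in\Phi_J$ such that $U_\beta$ fixes $B(c_+,r)$. The group $U_\beta$ fixes a chamber of $R$, so $U_\beta\leq P$. Let $u\in U_\beta$ and $v\in V_\alpha$, and consider
$$(uvu\inv)v\inv=u(vu\inv v\inv).$$
The left-hand side belongs to $V$, so it fixes $c_-$. The right-hand side fixes $B(c_+,1)$ pointwise. This commutator therefore belongs to $Z\leq H$. Thus $\pi(U_\beta)$ centralizes the groups $\pi(U_{\pm\alpha_s})$, which generate $G/H$.
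\end{proof}

\section{Compact hyperbolic Weyl groups}\label{s:hyp}

In this section \emph{every proper standard parabolic subgroup of $W$ is finite}. Our aim is the following counterpart of Proposition~\ref{prop:par}.

\begin{prop}\label{prop:hyp}
Let $H$ be a normal subgroup of $G$ not contained in $Z$. Then the image of some root group is central in $G/H$.
\end{prop}

\subsection{Caps}
Under the present assumption, $W$ acts on the real hyperbolic space of dimension $|S|-1\geq2$ as a discrete reflection group whose fundamental chamber is a compact simplex \cite[\S6.9]{Dav}. Furthermore $A$ is invertible. Indeed its proper principal minors are positive, so $\det A=0$ would make it affine \cite[Proposition 4.7]{Kac}.

We use the Klein model: a Euclidean unit ball $D$, with closure $\overline D$ and boundary $\partial D$. We place the center $o$ inside the fundamental chamber. Walls are extended to $\overline D$, where they are sections by affine hyperplanes. A root $\alpha$ determines a \emph{cap} $\widehat\alpha$, which is the intersection of $\overline D$ with an open half-space. We have $w\in\alpha$ if and only if $wo\in\widehat\alpha$, and inclusion of roots is inclusion of caps. A point of $\partial D$ is \emph{generic} if it lies on no wall. Generic points form a dense $W$-invariant subset of $\partial D$. Distances and diameters in $\overline D$ are Euclidean.

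\begin{itemize}
\item[(H1)] For each $\varepsilon>0$, only finitely many negative roots have a cap of diameter greater than $\varepsilon$. This is the local finiteness of the walls. The segment from $o$ to any $\xi\in\partial D$ crosses infinitely many walls, so $\xi$ lies in arbitrarily small caps.
\item[(H2)] There are $a,b>0$ such that $|xo-xso|\leq ae^{-b\ell(x)}$ for all $x\in W$ and $s\in S$. Indeed $x\mapsto xo$ is a quasi-isometry to hyperbolic space. Moreover a hyperbolic unit vector at hyperbolic distance $r$ from $o$ has Euclidean norm at most $1/\cosh r$.
\end{itemize}

For a relatively open subset $O\subseteq\overline D$, we put
$$U(O)=\la U_\gamma:\widehat\gamma\subseteq O\ra .$$
This group is normalized by $T$, and $n_wU(O)n_w\inv=U(wO)$. It fixes $c_-$ if $o\notin O$. It contains a root group if $O$ meets $\partial D$.

\subsection{Centralizers of root groups}

\begin{lem}\label{lem:comm}
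Let $\alpha\in\Phi$ and $\xi\in\widehat\alpha\cap\partial D$. Then $U_\alpha$ centralizes $U(O)$ for some open neighborhood $O$ of $\xi$.
\end{lem}

\begin{proof}
We first find roots $\gamma_1,\dots,\gamma_k$ which span the root space and satisfy $\xi\in\widehat\gamma_j\subseteq\widehat\alpha$. Let $w_0=1,w_1,\dots$ be the successive chambers whose interior is met by the segment from $o$ to $\xi$. For $p<q$, consider the roots containing $w_q$ but not $w_p$. Their caps contain $\xi$, and by (H1) they are contained in $\widehat\alpha$ if $p$ is large. Their span is the image under $w_p$ of the span of those $\alpha_s$ for which $s$ occurs in a reduced expression of $w_p\inv w_q$. For $q$ large every $s$ occurs, since proper parabolic subgroups are finite. These roots are the required $\gamma_j$.

Suppose that the lemma fails. Then there are roots $\beta_i\subsetneq\alpha$ whose caps converge to $\{\xi\}$ and such that $[U_\alpha,U_{\beta_i}]\neq1$. Nested pairs are prenilpotent, so (INT) gives roots $\theta_i$ with
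$$C\theta_i=p_i\alpha+q_i\beta_i,\qquad p_i,q_i\in\Z_{>0}.$$
This relation implies $\beta_i\subseteq\theta_i\subseteq\alpha$. Pairing it with $\theta_i^\vee$ gives $2C=p_i\la\alpha,\theta_i^\vee\ra+q_i\la\beta_i,\theta_i^\vee\ra$. By \eqref{eq:sign}, the integers $p_i$, $q_i$ and $\la\alpha,\theta_i^\vee\ra$ lie between $1$ and $2C$. In particular the sequence $(\theta_i)$ takes each value only finitely often, as $(\beta_i)$ does.

By (H1), only finitely many positive roots are contained in $\alpha$. So $\theta_i$ is eventually negative, and the diameter of $\widehat\theta_i$ tends to $0$. As $\widehat\theta_i\supseteq\widehat\beta_i$, these caps converge to $\{\xi\}$. For large $i$ and all $j$ we thus have $\theta_i\subseteq\gamma_j\subseteq\alpha\subseteq-r_\alpha\gamma_j$. Applying \eqref{eq:sign} twice, we get
$$0<\la\gamma_j,\theta_i^\vee\ra<\la\gamma_j,\alpha^\vee\ra\la\alpha,\theta_i^\vee\ra\leq2C\la\gamma_j,\alpha^\vee\ra .$$
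The $\gamma_j$ span the root space and $A$ is invertible, so these bounded integers determine $\theta_i^\vee$, hence $\theta_i$. Only finitely many values of $\theta_i$ are therefore possible, a contradiction.
\end{proof}

\begin{lem}\label{lem:ray}
Let $1=y_0,y_1,\dots$ be a minimal gallery in $W$ such that $y_jo$ converges to a generic point $\xi$. If $m\in G$ fixes all the chambers $y_jc_+$, then $m$ normalizes $U(O)$ for every sufficiently small open neighborhood $O$ of $\xi$.
\end{lem}

\begin{proof}
Let $Y=\la U_\beta:\xi\in\widehat\beta\ra$. By Lemma~\ref{lem:comm}, each element of $Y$ centralizes $U(O)$ for small $O$. So it suffices to prove that $m\in YT$.

As $\xi$ is generic, $Y$ contains one of the two root groups attached to each wall. Hence $\B_-=YWc_-$ by (T2). Choose $u\in Y$ and $w\in W$ with $umc_-=wc_-$. For large $j$ the element $u$ fixes $y_jc_+$, and so does $um$. Invariance of the codistance gives $y_j=\delta^*(wc_-,y_jc_+)=w\inv y_j$, so $w=1$. Thus the coset $Ym$ contains an element fixing both $c_-$ and $y_jc_+$.

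If $j>0$, let $\beta$ be the root containing $y_j$ but not $y_{j-1}$. By minimality, it is negative and contains $y_i$ for all $i\geq j$. Since $\xi$ is generic, this gives $\xi\in\widehat\beta$. The group $U_\beta\leq Y$ fixes $c_-$ and $y_jc_+$, and it is transitive on the other chambers of the panel containing $y_jc_+$ and $y_{j-1}c_+$. So $Ym$ contains an element fixing $c_-$ and $y_{j-1}c_+$. By descending induction, $Ym$ meets $T$.
\end{proof}

\subsection{Divergence of galleries}
The next lemma says that one element of $W$ can be lengthened without shortening another by the same amount. It is false for the infinite dihedral group.

\begin{lem}\label{lem:branch}
There is an integer $L\geq1$ such that for all $x,x'\in W$, some $y\in W$ satisfies
$$\ell(y)=L,\qquad\ell(xy)=\ell(x)+L,\qquad\ell(x'y)>\ell(x')-L .$$
\end{lem}

\begin{proof}
Let $I(w)$ be the set of negative roots containing $w$. Then $\ell(xy)$ is the size of the symmetric difference of $I(x\inv)$ and $I(y)$. So we look for $y$ of length $L$ with $I(y)\cap I(x\inv)=\varnothing$ and $I(y)\not\subseteq I(x'^{-1})$.

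Choose $\rho>0$ such that the closed ball $D_\rho$ of radius $\rho$ about $o$ lies inside the fundamental chamber. By (H1), we can cover $\partial D$ by finitely many caps of negative roots, each of diameter less than $\rho/2$. These caps cover a shell $\{r_0\leq|q|\leq1\}$ with $\rho<r_0<1$. Fix $r_1\in(r_0,1)$, and let $L$ be the largest length of a chamber meeting the ball of radius $r_1$.

Given $x$, write $x\inv o=-\lambda e$, where $\lambda\geq0$ and $e$ is a unit vector. Consider the half-cylinder
$$\Omega=\{te+v\in D:\ t\geq0,\ v\perp e,\ |v|\leq\rho\}.$$
The segment from $x\inv o$ to any point of $\Omega$ meets $D_\rho$. The cap of a root in $I(x\inv)$ is convex, contains $x\inv o$ and misses $D_\rho$. So it misses $\Omega$.

Since $\dim D\geq2$, there are two points $q,q'\in\Omega$, lying on no wall, with norms in $(r_0,r_1)$ and with $|q-q'|>\rho$. They belong to two caps of our cover, and these caps are disjoint. One of the two misses $x'^{-1}o$; say it is $\widehat\gamma\ni q$. Let $y'$ be the chamber containing $q$. Then
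$$\ell(y')\leq L,\qquad I(y')\cap I(x\inv)=\varnothing,\qquad\gamma\in I(y')\setminus I(x'^{-1}).$$
As $W$ is infinite, we can lengthen $xy'$ on the right, one letter at a time, until we reach an element $xy$ of length $\ell(x)+L$. Then $\ell(y)=L$ and $I(y)\supseteq I(y')$, so $y$ is as required.
\end{proof}

\subsection{Intersections of conjugates}
We come to the main step. Its point is that no assumption is made on the relative position of $g_1c_-$ and $g_2c_-$.

\begin{prop}\label{prop:key}
Let $O_1,O_2$ be open subsets of $\overline D$ meeting $\partial D$. There are $x_1,x_2\in W$ with the following property. Whenever $g_1,g_2\in G$ satisfy $g_1x_1c_+=g_2x_2c_+$, the group
$$g_1U(O_1)g_1\inv\cap g_2U(O_2)g_2\inv$$
contains a conjugate of $U(O)$ for some open set $O$ meeting $\partial D$.
\end{prop}

\begin{proof}
We may shrink $O_1$ and $O_2$ so that they miss $o$. Let $L$ be as in Lemma~\ref{lem:branch}.

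\smallskip
\emph{Step 1: choice of $x_1$ and $x_2$.} Pick a generic point $\zeta_i\in O_i\cap\partial D$. By (H1), it has a closed convex neighborhood $E_i\subseteq O_i$ in $\overline D$ such that every negative root whose wall meets $E_i$ has its cap in $O_i$.

Consider sequences $x(0)=x_i,x(1),\dots$ in $W$, with consecutive terms equal or adjacent, such that
\begin{equation}\label{eq:escape}
\ell(x(t))\geq\ell(x_i)+\frac{t}{6L}-2L\qquad\text{for all }t\geq0 .
\end{equation}
By (H2), all the points $x(t)o$ and $x(t)so$, for $s\in S$, lie within distance $a'e^{-b\ell(x_i)}$ of $x_io$. Here $a'$ depends only on $a$, $b$ and $L$. We choose $x_i$ with $x_io$ so close to $\zeta_i$ that, for any such sequence, all these points lie in $E_i$. Then:
\begin{equation}\label{eq:walls}
\text{the negative root $\gamma$ whose wall separates $x(t)$ from $x(t)s$ satisfies }U_\gamma\leq U(O_i).
\end{equation}

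\smallskip
\emph{Step 2: construction of a gallery.} Let $g_1,g_2$ be as in the statement. Put $e_i=g_ic_-$, and let $\Delta$ be the gallery distance from $e_1$ to $e_2$. We construct a gallery $d_0,d_1,\dots$ in $\B_+$, starting from $d_0=g_ix_ic_+$. We write $x_i(t)=\delta^*(e_i,d_t)$, and $s_t$ for the type of the step from $d_t$ to $d_{t+1}$. By (T3),
$$x_i(0)=x_i,\qquad x_i(t+1)\in\{x_i(t),x_i(t)s_t\},\qquad|\ell(x_1(t))-\ell(x_2(t))|\leq\Delta .$$
If $\ell(x_i(t)s)>\ell(x_i(t))$, there is a unique way to choose $d_{t+1}$ in the $s$-panel of $d_t$ so that $x_i(t+1)=x_i(t)s$. We call this an \emph{$i$-step} of type $s$.

An \emph{$i$-round} starting at time $t$ is defined as follows. Let $j$ be the other index, and apply Lemma~\ref{lem:branch} to $x=x_i(t)$ and $x'=x_j(t)$. Then perform $L$ successive $i$-steps, following a reduced expression of the element $y$ so obtained. The length of $x_i(\cdot)$ increases by $L$. The length of $x_j(\cdot)$ decreases by at most $L-1$. Indeed, a decrease by $L$ would require $x_j(t+L)=x_j(t)y$, which contradicts the choice of $y$. So a $1$-round followed by a $2$-round takes $2L$ steps and increases both lengths by at least $1$.

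We begin with $3\Delta$ such pairs of rounds, ending at time $t_1=6L\Delta$. Up to that time both sequences $x_i(\cdot)$ satisfy \eqref{eq:escape}, and $\ell(x_i(t_1))\geq\ell(x_i)+3\Delta$.

Next, choose a geodesic ray from $o$ which passes through the interior of the chamber $x_1(t_1)$, avoids all faces of codimension two, and ends at a generic point $\eta$. It defines a minimal gallery in $W$ issuing from $1$. From time $t_1$ on we perform only $1$-steps, so that $x_1(t)$ follows this gallery. For $t=t_1+j$ we have $\ell(x_1(t))=\ell(x_1(t_1))+j$, and therefore
$$\ell(x_2(t))\geq\ell(x_2(t_1))+j-2\Delta\geq\ell(x_2)+\Delta+j\geq\ell(x_2)+\frac{t}{6L}.$$
Thus both sequences satisfy \eqref{eq:escape} at all times.

For $t\geq t_1$, the integer $\ell(x_1(t))-\ell(x_2(t))$ is nondecreasing and bounded. So it is constant from some time $t_0\geq t_1$ on, and from then on every step is also a $2$-step. Hence
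$$x_i(t_0+j)=x_i(t_0)y_j\qquad(i=1,2,\ j\geq0)$$
for one and the same minimal gallery $1=y_0,y_1,\dots$. The points $y_jo$ converge to the generic point $\xi=x_1(t_0)\inv\eta$. By Step 1, we have $x_i(t_0)\xi\in E_i\subseteq O_i$ for $i=1,2$.

\smallskip
\emph{Step 3: straightening the gallery.} We claim that for each $t$ there is $k_i(t)\in U(O_i)$ with
$$d_t=g_ik_i(t)\,x_i(t)c_+ .$$
Take $k_i(0)=1$, and suppose that $k_i(t)$ has been found. The chamber $(g_ik_i(t))\inv d_{t+1}$ lies in the $s_t$-panel of $x_i(t)c_+$. By (T2) and \eqref{eq:walls}, it is equal to $uxc_+$ for some $u\in U(O_i)$ and some $x\in\{x_i(t),x_i(t)s_t\}$. Put $k_i(t+1)=k_i(t)u$. This element fixes $c_-$, so $x=\delta^*(e_i,d_{t+1})=x_i(t+1)$. The claim follows. For $t\geq t_0$ the step is an $i$-step, so by the uniqueness in (T3) we may take $u=1$.

\smallskip
\emph{Step 4: conclusion.} Put $h_i=g_ik_i(t_0)n_{x_i(t_0)}$. By Step 3, we have $h_1y_jc_+=d_{t_0+j}=h_2y_jc_+$ for all $j\geq0$. By Lemma~\ref{lem:ray}, the point $\xi$ has an open neighborhood $O$ such that $h_1\inv h_2$ normalizes $U(O)$. We may also require that $x_i(t_0)O\subseteq O_i$ for $i=1,2$. Then $h_1U(O)h_1\inv=h_2U(O)h_2\inv$. For both values of $i$, this group is contained in
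$$g_ik_i(t_0)\,U(O_i)\,k_i(t_0)\inv g_i\inv=g_iU(O_i)g_i\inv .\qedhere$$
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:hyp}]
Call a subgroup of $G/H$ \emph{large} if it contains a conjugate of $\pi(U(O))$ for some open set $O$ meeting $\partial D$.

The intersection of two large subgroups is large. Indeed, suppose that they contain $\pi(g_iU(O_i)g_i\inv)$, for $i=1,2$ respectively, and let $x_1,x_2$ be given by Proposition~\ref{prop:key}. By (T4), we may multiply $g_2$ on the left by an element of $H$ so that $g_1x_1c_+=g_2x_2c_+$. This does not change $\pi(g_2)$, and Proposition~\ref{prop:key} now applies.

By Lemma~\ref{lem:comm}, the centralizer of each $\pi(U_\alpha)$ is large. The center of $G/H$ is the intersection of the centralizers of the finitely many groups $\pi(U_{\pm\alpha_s})$. So it is large, and it contains the image of a root group.
\end{proof}

\section{Simplicity}\label{s:simple}

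\subsection{Integral twin root data}
The following statement puts no finiteness or nilpotency assumption on the root groups.

\begin{theorem}\label{thm:main}
Let $(\Lambda,\{U_\alpha\}_{\alpha\in\Phi})$ be an integral twin root datum whose Weyl group is irreducible, infinite and non-affine. The lower central series of $\Lambda^\dagger$ is eventually constant, and its last term $\Lambda^0$ has the following properties.
\begin{itemize}
\item[(i)] It is not central in $\Lambda^\dagger$. Every subgroup of $\Lambda$ which is normalized by $\Lambda^\dagger$ and does not centralize it contains $\Lambda^0$.
\item[(ii)] The image of $X_s$ in $\Lambda^\dagger/\Lambda^0$ is equal to that of $U_{\alpha_s}$, and these images commute with one another. In particular $\Lambda^\dagger/\Lambda^0$ is a quotient of $\prod_{s\in S}U_{\alpha_s}$, and it is trivial if every $X_s$ is perfect.
\item[(iii)] If $\Lambda^0$ has finite index in $\Lambda^\dagger$, then $\Lambda^0/Z(\Lambda^0)$ is simple.
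\end{itemize}
\end{theorem}

\begin{proof}
We shall use the fact that a nilpotent group generated by conjugates of a subgroup is equal to that subgroup. Since $U_{\alpha_s}\neq U_{-\alpha_s}$, it shows in particular that $X_s$ is not nilpotent. So neither is $G=\Lambda^\dagger$.

\smallskip
(i). Let $H$ be a non-central normal subgroup of $G$. By Proposition~\ref{prop:par} or Proposition~\ref{prop:hyp}, some root group has central image in $G/HZ$. By Lemma~\ref{lem:nil}, the quotient of $G/HZ$ by its center is nilpotent of class at most $|S|-1$. So $G/H$ is nilpotent of class at most $|S|+1$. In other words, $H$ contains the term of index $|S|+2$ of the lower central series of $G$; call it $\Lambda^0$. No term of this series is central, because $G$ is not nilpotent. Hence they all contain $\Lambda^0$, which is thus the last term.

Now let $H\leq\Lambda$ be normalized by $G$. If $H\cap G$ is not central in $G$, it contains $\Lambda^0$. Otherwise $[H,G]\leq H\cap G\leq Z$, so $H$ normalizes the stabilizer in $G$ of each chamber of $\B_+$. Distinct chambers have distinct stabilizers. So $H$ acts trivially on $\B_+$, and it centralizes $G$ by (T4).

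\smallskip
(ii). The image of $X_s$ in $G/\Lambda^0$ is nilpotent. Hence it is equal to the image of $U_{\alpha_s}$, and also to that of $U_{-\alpha_s}$. These images commute for distinct $s$ by (T1).

\smallskip
(iii). View $G/Z$ as a group of permutations of $\B_+$, with the topology of pointwise convergence. Let $M$ be the image of $\Lambda^0$. By (i), it is the smallest nontrivial normal subgroup of $G/Z$.

The subgroup $M$ is dense. Indeed, by (ii) the image of $U_\alpha$ in $G/\Lambda^0$ is normal, so it depends only on the $W$-orbit of $\alpha$. Each orbit contains infinitely many positive roots. By Lemma~\ref{lem:fix}, the pointwise stabilizer of any ball therefore maps onto $G/\Lambda^0$.

Let $M_1$ be a nontrivial normal subgroup of $M$. Its closure is normal in $G/Z$, so it contains $M$. Thus $M_1$ is dense. As $G/Z$ is not abelian, two nontrivial normal subgroups of $M$ cannot commute, and so they intersect nontrivially. Since $M$ has finite index, $M_1$ has finitely many conjugates in $G/Z$. Their intersection is a nontrivial normal subgroup of $G/Z$, whence $M_1=M$. So $M=\Lambda^0/(\Lambda^0\cap Z)$ is simple and non-abelian, and consequently $\Lambda^0\cap Z=Z(\Lambda^0)$.
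\end{proof}

\begin{remark}
The theorem applies to every twin root datum with an irreducible right-angled Weyl group of rank at least three, provided that the root groups of any prenilpotent pair of distinct roots commute. To check (INT), take $A_{st}\in\{0,-2\}$ for $s\neq t$. This covers the groups with mixed ground fields of \cite{RR06}, whatever the sizes of those fields. On the other hand, \cite[Theorem 19]{CR09} concerns twin building lattices which are not assumed to be integral. That abstract statement is not a consequence of ours.
\end{remark}

\subsection{Kac-Moody groups}

\begin{proof}[Proof of the Simplicity theorem]
Theorem~\ref{thm:main} applies by Proposition~\ref{prop:KM}. Each $X_s$ is generated by the rational points of two opposite unipotent radicals in a reductive $\K$-group of semisimple $\K$-rank one \cite[\S12.5]{Rem02}.

If $|\K|\geq4$, the groups $X_s$ are perfect by \cite{Ti64}, so $\Lambda^0=\Lambda^\dagger$. If $|\K|\leq3$, the root groups are finite, so $\Lambda^0$ has finite index by Theorem~\ref{thm:main}(ii). Assertions (i) and (ii) follow in all cases.

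If $\Lambda$ is split, its root groups are abelian. If $|\K|=3$, each $X_s$ is a central quotient of some $\mathrm{SL}_2(3^k)$ or $\mathrm{SU}_3(3^k)$, so it is perfect unless its root groups have order $3$. In both cases $\Lambda^\dagger/\Lambda^0$ is abelian, by Theorem~\ref{thm:main}(ii). This means that $\Lambda^0=[\Lambda^\dagger,\Lambda^\dagger]$.
\end{proof}

\begin{remarks}
1. The passage to $\Lambda^0$ is needed for very small fields. An example over $\F_2$ with $\Lambda^\dagger$ mapping onto $(\Z/2\Z)^3$ is given in \cite[\S4.1]{CR09}.

2. Let $A$ have size $n\geq3$, with all off-diagonal entries equal to $-2$. The growth series of $W$ has radius of convergence $1/(n-1)$, so $\mathcal{G}_A(\F_q)$ is a twin building lattice only when $q\geq n$. For $4\leq q<n$ we obtain finitely generated simple groups which act properly on a product of two buildings with infinite covolume.
\end{remarks}

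\end{document}
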